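\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\RR}{\mathbb R}\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\BB}{\mathbb B}
\newcommand{\be}{\beta}\newcommand{\om}{\omega}\newcommand{\vp}{\varphi}
\newcommand{\eps}{\epsilon}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\MA}{\operatorname{MA}}\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Supp}{\operatorname{Supp}}\newcommand{\Aut}{\operatorname{Aut}}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}

\title{Small angle limits and special Lagrangian fibrations\\ for pairs with maximal boundary}
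\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Motivated by the small angle problem for asymptotically log Fano varieties, we study K\"ahler--Einstein edge metrics along a log canonical anticanonical divisor with maximal boundary. We show that, as the angle tends to zero, they subconverge smoothly to semi-flat metrics over an open set of full measure in the cone over the dual complex. It follows that all but an arbitrarily small fraction of the volume is fibered by special Lagrangian tori. The same holds for twisted metrics that exist on every polarized log Calabi--Yau manifold with maximal boundary. This establishes the generic form of the Strominger--Yau--Zaslow conjecture for such pairs in all dimensions, with no symmetry or rationality assumption. It applies, for instance, to every smooth cubic threefold. The proof combines Alexandrov's theorem with $L^2$ estimates, and uses neither non-Archimedean geometry nor canonical bases.
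\end{abstract}

\tableofcontents

\section{Introduction}

This article concerns two questions about the complement of an anticanonical divisor. The first comes from the uniformization of K\"ahler edge manifolds, and asks what becomes of a K\"ahler--Einstein edge metric when its angle closes up. The second comes from mirror symmetry, and asks whether the complement is fibered by special Lagrangian tori. When the divisor is as degenerate as log canonicity allows, we show that the first question leads to an answer to the second.

\subsection{The small angle regime}

Cheltsov and Rubinstein \cite{CR} introduced asymptotically log Fano pairs as the natural setting for positively curved K\"ahler--Einstein edge (KEE) metrics of small angle. They predicted that Calabi--Yau geometry emerges in the limit \cite[Conjectures 1.8 and 1.11]{CR}. Their class $(\aleph)$ consists of the pairs whose boundary is anticanonical. For a smooth anticanonical divisor the limit was determined by Biquard--Guenancia \cite{BG}: the metrics collapse to an interval, and the Tian--Yau metric bubbles off at one end. Their proof glues explicit models.

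All the pairs of class $(\aleph)$ with reducible boundary in the classification of \cite{CR} lie at the opposite extreme, where in general no explicit model is available. We now describe this extreme in any dimension.

Let $X$ be a projective manifold of dimension $n$. Let $D$ be an effective $\QQ$-divisor such that $(X,D)$ is log canonical and $K_X+D\sim_\QQ0$. We call $(X,D)$ a \emph{log Calabi--Yau pair}. The open set $U=X\setminus\Supp D$ carries a nowhere zero holomorphic $n$-form $\Omega$ with divisor $-D$, possibly defined only up to roots of unity. Let $\pi\colon Y\to X$ be a log resolution obtained by blowing up smooth centers over $\Supp D$. Let $E_j$ be the components of $\pi^{-1}(\Supp D)$, and write
$$
K_Y+\sum_j(1-a_j)E_j=\pi^*(K_X+D),\qquad a_j\ge0 .
$$

\begin{definition}
A \emph{corner} is a point of $Y$ lying on $n$ of the divisors $E_j$ with $a_j=0$. The pair $(X,D)$ has \emph{maximal boundary} if it has a corner.
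\end{definition}

This condition, also called coregularity zero, is independent of $\pi$.

Fix an effective $\QQ$-divisor $B$ with $\Supp B=\Supp D$; the basic choice is $B=D$. For small $\be>0$ the pair $(X,D-\be B)$ is Kawamata log terminal, and $-(K_X+D-\be B)\sim_\QQ\be B$. We always take $\be$ rational. We consider two families of K\"ahler currents with bounded potentials, smooth on $U$.

\begin{itemize}
\item[(KE)] The divisor $B$ is ample, and $\om_\be\in2\pi\be c_1(B)$ satisfies
$$\Ric\om_\be=\om_\be+2\pi[D-\be B].$$
Here we assume that such metrics exist for all sufficiently small $\be$.
\item[(T)] The line bundle $L$ is ample, and $\om_\be\in2\pi\be c_1(L)$ is determined by
$$\om_\be^n=\mathrm{const}\cdot|s_B|^{2\be}\,|\Omega|^2 .$$
Here $|s_B|$ is the norm of the canonical section of $B$ in a fixed smooth metric, and $|\Omega|^2=i^{n^2}\Omega\wedge\bar\Omega$. These twisted metrics always exist \cite{Yau,Ko,BBEGZ}.
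\end{itemize}

When $D=\sum D_i$ has simple normal crossings and $B=\sum b_iD_i$, the metrics (KE) are the KEE metrics of \cite{CR}, with angle $2\pi\be b_i$ along $D_i$. For more singular $D$ they are understood in the sense of \cite{BBEGZ}.

\subsection{Special Lagrangian fibrations}

A Lagrangian submanifold of $U$ is \emph{special} if $\Omega$ has constant phase on it. Extending the conjecture of Strominger--Yau--Zaslow (SYZ) \cite{SYZ}, Auroux \cite{Au} proposed that $U$ is fibered by special Lagrangian tori, whose moduli give the mirror of $X$. Our main result is the generic form of this prediction.

\begin{theorem}\label{thm:SYZ}
Let $(X,D)$ be a log Calabi--Yau pair with maximal boundary, and let $\om_\be$ be a family of type {\rm(KE)} or {\rm(T)}. Let $\delta>0$. Then for all sufficiently small $\be$ there is an open set $U_\be\subset U$ which admits a smooth fibration by special Lagrangian $n$-tori for $(\om_\be,\Omega)$, and satisfies
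$$
\int_{U_\be}\om_\be^n\ge(1-\delta)\int_X\om_\be^n .
$$
\end{theorem}

The existence assumption in (KE) is often automatic.

\begin{corollary}\label{cor:Fano}
Let $X$ be a K\"ahler--Einstein Fano manifold with finite automorphism group, and let $(X,D)$ be a log Calabi--Yau pair with maximal boundary. Then $(X,(1-\be)D)$ admits a K\"ahler--Einstein metric for all $\be\in(0,1)$, and Theorem \ref{thm:SYZ} applies to these metrics. Every smooth cubic threefold carries such a divisor $D$.
\end{corollary}

Cubic threefolds are irrational \cite{CG}. Thus the fibrations exist even when $U$ contains no open algebraic torus.

\subsection{The small angle limit}

Theorem \ref{thm:SYZ} is deduced from a description of the limit. At each corner choose coordinates $z_1,\dots,z_n$ on a neighborhood of the closed unit polydisc, in which $\pi^{-1}(\Supp D)=\{z_1\cdots z_n=0\}$. We take these charts to be disjoint, and put
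\begin{equation}\label{eq:w}
w=x+iy=-\be\log z,\qquad x\in\RR^n_{>0},\quad y\in\RR^n/2\pi\be\ZZ^n .
\end{equation}
The orthants $\RR^n_{>0}$ are the open maximal faces of the cone over the dual complex of $(X,D)$. If $m_j$ is the multiplicity of $\pi^*B$ along $\{z_j=0\}$, set $\ell(x)=2\sum m_jx_j$. Put $t=1$ in case (KE) and $t=0$ in case (T).

\begin{theorem}\label{thm:limit}
In the setting of Theorem \ref{thm:SYZ}, the following holds, after pulling back $\om_\be$ by suitable elements of $\Aut_0(X,D)$ in case {\rm(KE)}. Every sequence $\be\to0$ has a subsequence for which there are, at each corner, a constant $c>0$, a bounded convex function $u$ on $\RR^n_{>0}$, and an open set $\mathcal R\subset\RR^n_{>0}$ of full Lebesgue measure, such that:
\begin{itemize}
\item[(i)] on $\mathcal R$ the function $u$ is smooth and solves $\det D^2u=c\,e^{-tu-\ell}$;
\item[(ii)] in the coordinates \eqref{eq:w}, $\om_\be$ converges to the semi-flat metric $\ddb\, u(x)$ with all derivatives, locally uniformly in $x\in\mathcal R$ and uniformly in $y$.
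\end{itemize}
\end{theorem}

In case (KE) the function $\Phi=u+\ell$ solves $\det D^2\Phi=c\,e^{-\Phi}$. So a KEE metric of small angle is generically modelled on a toric K\"ahler--Einstein metric, even if $X$ has no vector fields.

We do not prove that $u$ is independent of the subsequence, and we say nothing about singular fibers or about extending the fibration to all of $U$. Some condition on the K\"ahler form is certainly needed for a global fibration, as Yuan has shown already on $(\CC^*)^n$ \cite{Yuan}.

\subsection{Earlier work and outline of the proof}

Special Lagrangian fibrations on open Calabi--Yau manifolds have been constructed using torus actions \cite{Gross,Au}, and in dimension two by Collins--Jacob--Lin \cite{CJL} for complete Ricci-flat metrics. The work closest to ours is that of Y.~Li on maximal degenerations of compact Calabi--Yau manifolds, from which we take the generic formulation of the conjecture. Li showed that $C^0$ convergence of potentials to a solution of a real Monge--Amp\`ere equation yields the fibration, by way of theorems of Savin \cite{Savin} and Y.~Zhang \cite{Zhang}; see \cite{LiFermat,LiNA}. He recently obtained this convergence in general \cite{LiVal}, using non-Archimedean pluripotential theory and the valuatively independent bases that Blum--Liu \cite{BL} construct by birational geometry.

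We follow Li in the last part of the argument. The difficulty is the $C^0$ convergence, and here our method is different. On a corner chart the potential $\vp_\be$ of $\om_\be$ lies below its maximum $u_\be(x)$ over the torus, which is convex. A priori $\vp_\be$ may dip far below $u_\be$ on a very thin set, and such dips must be excluded.

Let $x_0$ be a point where $u=\lim u_\be$ is twice differentiable. On a ball of radius $r$ about $x_0$ the slope of $u$ varies by an amount comparable to $r$, but it jumps by only $o(r)$. This leaves room for an integer $m$ with
$$
\text{(jump of the slope)}\ \lesssim\ 1/m\ \ll\ r .
$$
The first inequality gives good integrability of $e^{-m\vp_\be/\be}$ despite the dips. The second provides monomials that are sharply peaked for this weight. By H\"ormander's method they extend, with negligible error, to global sections of $mL$. These sections are barriers that keep $\vp_\be$ within $o(r^2)$ of a quadratic polynomial, which is the input that Savin's theorem requires.

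Peak sections go back to Tian \cite{Tian}. Combining Savin's theorem with almost everywhere second order expansions is familiar from partial regularity theory \cite{ASS}. Our uniform pluripotential estimates adapt Ko\l odziej's method \cite{Ko}, as Li did for degenerating families \cite{LiSkoda}.

Section \ref{sec:uniform} contains these uniform estimates, Section \ref{sec:peak} the construction of barriers, and Section \ref{sec:smooth} the proof of Theorem \ref{thm:limit}. Theorem \ref{thm:SYZ} and Corollary \ref{cor:Fano} are proved in Section \ref{sec:fib}.

\subsection{Conventions}

Put $\rho=-\log|s_B|^2$, normalized so that $\rho\ge0$, and
$$
Z_\be=\int_Ue^{-\be\rho}|\Omega|^2,\qquad \mu_\be=Z_\be^{-1}e^{-\be\rho}|\Omega|^2 .
$$
Fix a smooth metric on $L$ whose curvature is a K\"ahler form $\om_0$. In case (KE) we take $L=B$ and use the same metric to define $\rho$. For a bounded $\om_0$-plurisubharmonic ($\om_0$-psh) function $\psi$, let $\MA(\psi)$ be $(\om_0+\ddb\psi)^n$ divided by its total mass. We call $\psi$ \emph{normalized} if $\sup_X\psi=0$. In both cases $\om_\be=\be(\om_0+\ddb\psi_\be)$, where $\psi_\be$ is normalized and
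\begin{equation}\label{eq:MA}
\nu_\be:=\MA(\psi_\be)=N_\be^{-1}e^{-t\be\psi_\be}\mu_\be,\qquad N_\be=\int e^{-t\be\psi_\be}\mu_\be\ge1 .
\end{equation}

We use the following standard facts, for which see \cite{GZ}.
\begin{itemize}
\item[(P1)] For bounded $\om_0$-psh functions, $\int_{\{\psi<\xi\}}\MA(\xi)\le\int_{\{\psi<\xi\}}\MA(\psi)$.
\item[(P2)] A compact non-pluripolar set $K$ has a bounded $\om_0$-psh extremal function $V\ge0$. It vanishes on $K$ outside a pluripolar set, and $\MA(V)$ is supported on $K$.
\item[(P3)] (Uniform Skoda theorem \cite{Ze}.) For an $L^1_{\rm loc}$-relatively compact family of psh functions $H$ and a compact set $K$, there is $\alpha>0$ such that $\int_Ke^{-\alpha H}$ is uniformly bounded. The same holds on $X$ for normalized $\om_0$-psh functions.
\end{itemize}

In a corner chart, the \emph{tube} over $A\subset\RR^n_{>0}$ is $T_\be(A)=\{x\in A\}$. Constants $C$ never depend on $\be$. We write $O(\be^\infty)$ for a quantity which, with all its derivatives, is $O(\be^k)$ for every $k$.

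\section{Estimates uniform in the angle}\label{sec:uniform}

\subsection{Concentration of the measure}

In a corner chart we have
\begin{equation}\label{eq:chart}
\pi^*\Omega=h(z)\,\frac{dz_1}{z_1}\wedge\dots\wedge\frac{dz_n}{z_n},\qquad \be\rho=\ell(x)+\be\cdot(\text{a smooth function of }z),
\end{equation}
where $h$ is holomorphic and nowhere zero.

\begin{lemma}\label{lem:mass}
For $\be\le1$ we have $C^{-1}\be^{-n}\le Z_\be\le C\be^{-n}$. Suppose that an open set $\mathcal R\subset\RR^n_{>0}$ of full measure is given at each corner, and let $\delta>0$. Then there are compact sets $K\subset\mathcal R$ such that the tubes $T_\be(K)$ have total $\mu_\be$-measure at least $1-\delta$ for all small $\be$.
\end{lemma}

\begin{proof}
Locally on $Y$, the density of $e^{-\be\rho}|\Omega|^2$ is comparable to $\prod|z_j|^{2(a_j+\be m_j-1)}$, with all $m_j>0$. Away from the corners fewer than $n$ of the $a_j$ vanish. So the complement of the corner polydiscs has mass $O(\be^{1-n})$. By \eqref{eq:chart}, the mass of $T_\be(A)$ is comparable to $\be^{-n}\int_Ae^{-\ell}dx$. Both claims follow, since $e^{-\ell}$ is integrable on the orthant.
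\end{proof}

The next lemma transfers integrability from one fixed angle $b\le1$ to all smaller angles.

\begin{lemma}\label{lem:holder}
Let $0<\gamma'<\gamma$. There is $C$ such that for all $\be\le b$ and all $\om_0$-psh $\psi$,
$$
\int e^{-\gamma'\be\psi}\mu_\be\le C\Big(\int e^{-\gamma b\psi}\mu_b\Big)^{\gamma'\be/\gamma b}.
$$
\end{lemma}

\begin{proof}
Put $\vartheta=\gamma'\be/\gamma b<1$ and $\be'=(\be-\vartheta b)/(1-\vartheta)$. Then
$$e^{-\gamma'\be\psi-\be\rho}=(e^{-\gamma b\psi-b\rho})^{\vartheta}(e^{-\be'\rho})^{1-\vartheta}.$$
H\"older's inequality gives the claim with the constant $Z_b^\vartheta Z_{\be'}^{1-\vartheta}/Z_\be$. This is bounded by Lemma \ref{lem:mass}, because $\be'\ge(1-\gamma'/\gamma)\be$ and $\rho\ge0$.
\end{proof}

\subsection{Exponential integrability}

Let $\mathcal E$ be the Monge--Amp\`ere energy, that is, the primitive of $\MA$ with $\mathcal E(0)=0$. Let $J(\psi)=\int\psi\,\MA(0)-\mathcal E(\psi)$. For normalized $\psi$ the number $e(\psi)=-\mathcal E(\psi)$ is nonnegative, and $J(\psi)-e(\psi)$ is uniformly bounded. In case (KE) the Ding functional of $(X,D-\be B)$ is, up to scaling and an additive constant,
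$$
F_\be(\psi)=-\mathcal E(\psi)-\be^{-1}\log\int e^{-\be\psi}\mu_\be .
$$
We need three known results.
\begin{itemize}
\item[(K1)] K\"ahler--Einstein potentials minimize $F_\be$ \cite[Theorem 4.8]{BBEGZ}.
\item[(K2)] Let $G$ be the identity component of the automorphism group of the pair. A K\"ahler--Einstein metric exists if and only if $F_\be$ is $G$-invariant and $F_\be(\psi)\ge\sigma\inf_{g\in G}J(g\cdot\psi)-A$ for some $\sigma,A>0$ \cite[Theorem 2.2]{Darvas}. This inequality passes from smooth to bounded potentials by approximation, since $G$ acts by isometries of the metric $d_1$ of \cite{Darvas}.
\item[(K3)] For a smooth volume form $dV$ and each $k>0$, normalized potentials satisfy $\log\int e^{-k\psi}dV\le C_k(1+e(\psi))$ \cite[Theorem 1.1]{BB}.
\end{itemize}

\begin{lemma}\label{lem:MT}
Given $\sigma\in(0,1)$ and $A$, there are $p>1$ and $C$ with the following property. If $\psi$ is bounded and normalized, and $F_b(\psi)\ge\sigma e(\psi)-A$, then for $\be\le b$,
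$$
\log\int e^{-\be\psi}\mu_\be\le\log\int e^{-p\be\psi}\mu_\be\le\be(1-\sigma/2)\,e(\psi)+C .
$$
\end{lemma}

\begin{proof}
The function $I(\gamma)=\log\int e^{-\gamma b\psi}\mu_b$ is convex, and $I(1)\le b(1-\sigma)e(\psi)+C$ by assumption. The density of $\mu_b$ lies in $L^q$ for some $q>1$, so (K3) and H\"older's inequality give $I(2)\le C(1+e(\psi))$. Hence $I(\gamma)\le b(1-\sigma/2)e(\psi)+C$ for some $\gamma>1$ independent of $\psi$. Apply Lemma \ref{lem:holder} with $\gamma'=p\in(1,\gamma)$.
\end{proof}

Fix $b$ so small that $D-bB$ is effective with the same support as $D$ and, in case (KE), that $\om_\be$ exists for all $\be\le b$. In case (KE) the group $G=\Aut_0(X,D)$ preserves every $D-\be B$. We replace $\om_\be$ by a pullback for which
\begin{equation}\label{eq:gauge}
J(\psi_\be)\le\inf_{g\in G}J(g\cdot\psi_\be)+1 .
\end{equation}
Elements of $G$ multiply $\Omega$ by constants, so this does not affect Theorem \ref{thm:SYZ}.

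\begin{prop}\label{prop:skoda}
There are $\alpha,C>0$ such that $\int e^{-\alpha\be\xi}\nu_\be\le C$ for all $\be\le b$ and all normalized $\om_0$-psh functions $\xi$.
\end{prop}

\begin{proof}
By (P3) and H\"older's inequality, $\int e^{-\gamma b\xi}\mu_b\le C$ for some $\gamma>0$. Lemma \ref{lem:holder} then gives the claim with $\mu_\be$ in place of $\nu_\be$. This settles case (T).

In case (KE), (K2) at the angle $b$ and \eqref{eq:gauge} show that Lemma \ref{lem:MT} applies to all the $\psi_\be$, with fixed constants. By (K1), $F_\be(\psi_\be)\le F_\be(0)=0$. Thus
$$
\be e(\psi_\be)\le\log\int e^{-\be\psi_\be}\mu_\be\le\be(1-\sigma/2)e(\psi_\be)+C ,
$$
and so $\be e(\psi_\be)\le C$. Now Lemma \ref{lem:MT} and \eqref{eq:MA} bound $d\nu_\be/d\mu_\be$ in $L^p(\mu_\be)$. One more application of H\"older's inequality concludes the proof.
\end{proof}

\subsection{A quantitative domination principle}

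\begin{lemma}\label{lem:degiorgi}
For every $\Lambda\ge1$ there is $C_\Lambda$ with the following property. Let $\xi$ be $\om_0$-psh with $|\be\xi|\le\Lambda$, and put $\Theta(s)=\nu_\be\{\be(\xi-\psi_\be)>s\}$. If $\Theta(s)\le C_\Lambda^{-1}$, then
$$\be(\xi-\psi_\be)\le s+C_\Lambda\Theta(s)^{1/2n}\quad\text{on }X.$$
\end{lemma}

\begin{proof}
Let $\tau\in(0,1]$, and let $K\subset\{\be(\xi-\psi_\be)>s+\tau\}$ be compact with $\nu_\be(K)>0$. Let $V$ be its extremal function. Put $M=\sup V$, $\lambda=\tau/(2\Lambda+\be M)$, and
$$
\xi'=(1-\lambda)\xi+\lambda(V-M)-(s+\lambda\Lambda)/\be .
$$
Since $0\le V\le M$, we have $\be\xi-s-\tau\le\be\xi'\le\be\xi-s$. Therefore
$$K\subset\{\psi_\be<\xi'\}\subset\{\be(\xi-\psi_\be)>s\}.$$
As $\MA(\xi')\ge\lambda^n\MA(V)$, (P1) and (P2) give $\lambda^n\le\Theta(s)$. Proposition \ref{prop:skoda}, applied to $V-M$, gives
$$
\nu_\be(K)\le Ce^{-\alpha\be M}\le A(2\Lambda+\be M)^{-2n}=A\tau^{-2n}\lambda^{2n},
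$$
where $A$ depends on $\Lambda$ but not on $\be$. Taking the supremum over $K$, we obtain
$$
\Theta(s+\tau)\le A\tau^{-2n}\Theta(s)^2\qquad\text{for all }s\text{ and all }\tau\in(0,1].
$$
Suppose $0<\Theta(s)\le1/2A$, and put $\tau_k=(2^{1-k}A\Theta(s))^{1/2n}$. By induction, $\Theta(s+\tau_0+\dots+\tau_{k-1})\le2^{-k}\Theta(s)$. Hence $\be(\xi-\psi_\be)\le s+\sum\tau_k$ almost everywhere, which is also true when $\Theta(s)=0$. Since both functions are $\om_0$-psh, the inequality holds everywhere.
\end{proof}

\begin{prop}\label{prop:dom}
{\rm(i)} We have $-C\le\be\psi_\be\le0$. In particular $N_\be\le C$ and $\nu_\be\le C\mu_\be$.

{\rm(ii)} For every $s\in(0,1]$ there is $\delta>0$, independent of $\be$, such that every $\om_0$-psh function $\xi$ with $\nu_\be\{\be(\xi-\psi_\be)>s\}\le\delta$ satisfies $\be\xi\le\be\psi_\be+2s$ on $X$.
\end{prop}

\begin{proof}
(i) Take $\xi=0$ in Lemma \ref{lem:degiorgi}. By Proposition \ref{prop:skoda}, $\Theta(s)\le Ce^{-\alpha s}$, so the lemma applies for a fixed large $s$.

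(ii) We may replace $\xi$ by $\max(\xi,\psi_\be)$, so that $\be\xi\ge-C$. If $\delta\le1/2$, then $\be\xi\le1$ on a set of $\nu_\be$-measure at least $1/2$. Proposition \ref{prop:skoda}, applied to $\xi-\sup\xi$, then gives $\be\sup\xi\le C$. Now apply Lemma \ref{lem:degiorgi}.
\end{proof}

\section{Barriers from peak sections}\label{sec:peak}

\subsection{The convex limit}

Fix a corner. Choose $m_0$ such that $m_0L$ is a line bundle, and trivialize its pullback on the chart. Let $\phi_0$ be the corresponding smooth weight, so that $\pi^*\om_0=\ddb\phi_0$, and a section $g$ of $mL$ has norm $|g|_L^2=|g|^2e^{-m\phi_0}$. Put
$$
\vp_\be=\be(\phi_0+\psi_\be),\qquad u_\be(x)=\max_y\vp_\be(x+iy).
$$
Then $\om_\be=\ddb\vp_\be$. The functions $\vp_\be$ are psh and uniformly bounded, so the $u_\be$ are convex and uniformly bounded. In the coordinates $w$, equation \eqref{eq:MA} reads
\begin{equation}\label{eq:local}
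\det\Big(4\frac{\partial^2\vp_\be}{\partial w_j\partial\bar w_k}\Big)=f_\be\,e^{-t\vp_\be},\qquad
f_\be=\frac{\mathrm{const}}{\be^nZ_\be N_\be}\,|h|^2e^{-\be\rho+t\be\phi_0}.
\end{equation}
The numbers $\be^nZ_\be N_\be$ are bounded above and away from zero. On the tube over a compact set, a smooth function of $z=e^{-w/\be}$ differs from its value at $z=0$ by $O(\be^\infty)$. Thus every sequence $\be\to0$ has a subsequence along which, at each corner,
\begin{equation}\label{eq:subseq}
u_\be\to u\ \text{ locally uniformly},\qquad f_\be\to c\,e^{-\ell(x)}\ \text{ smoothly on tubes over compact sets},
\end{equation}
where $c>0$. We work along such a subsequence until the end of \S\ref{subsec:tori}.

By Alexandrov's theorem, for almost every $x_0$ there is a quadratic polynomial $Q$ with
\begin{equation}\label{eq:alex}
u(x)=Q(x)+o(|x-x_0|^2).
\end{equation}
Fix such a point. Let $A=D^2Q\ge0$, and let $\BB_r\subset\RR^n$ be the ball of radius $r$ about $x_0$.

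\begin{lemma}\label{lem:pos}
The matrix $A$ is positive definite.
\end{lemma}

\begin{proof}
Let $\kappa>0$. For small $r$, and then small $\be$, the function $u_\be-Q-\kappa|x-x_0|^2$ attains its maximum over $\overline\BB_r$ at an interior point. So $\vp_\be-Q-\kappa|x-x_0|^2$ has a local maximum in $T_\be(\BB_r)$. There \eqref{eq:local} gives $\det(A+2\kappa I)\ge C^{-1}$, with $C$ independent of $\kappa$. Let $\kappa\to0$.
\end{proof}

The following estimate is the heart of the article. The point is that it holds at every point of the tube.

\begin{prop}\label{prop:flat}
We have $\displaystyle\lim_{r\to0}\ \limsup_{\be\to0}\ r^{-2}\sup_{T_\be(\BB_r)}|\vp_\be-Q|=0$.
\end{prop}

The rest of this section contains its proof. Fix a small $\eps>0$. By \eqref{eq:subseq} and \eqref{eq:alex}, for every sufficiently small $r$, and then every sufficiently small $\be\le\eps r/3$,
\begin{equation}\label{eq:close}
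|u_\be-Q|\le\eps^2r^2\quad\text{on }\BB_{8r}.
\end{equation}
In particular $\vp_\be\le Q+\eps^2r^2$ on $T_\be(\BB_r)$. So it suffices to prove that, for small $\be$,
\begin{equation}\label{eq:goal}
\vp_\be\ge Q-C\eps r^2\quad\text{on }T_\be(\BB_r).
\end{equation}
In this section $C$, $C_1$, $C_2$ and $c_0$ are independent of $\eps$, $r$ and $\be$, while $C'$ may depend on $\eps$ and $r$.

\subsection{Choice of the tensor power}

\begin{lemma}\label{lem:int}
There is $c_0>0$ such that, for $0<m\le c_0/\eps r$,
$$
\int_{T_\be(\BB_{5r})}e^{m(u_\be-\vp_\be)/\be}\,|\Omega|^2\le C\be^{-n}.
$$
\end{lemma}

\begin{proof}
Let $q$ be a subgradient of $u_\be$ at $x\in\BB_{7r}$. For any unit vector $v$, convexity and \eqref{eq:close} give
$$
\eps r\,q\cdot v\le u_\be(x+\eps rv)-u_\be(x)\le\eps r\,\nabla Q(x)\cdot v+C\eps^2r^2 .
$$
Hence $|q-\nabla Q(x)|\le C\eps r$. So subgradients at two points of $\BB_{7r}$ at distance at most $3\be$ differ by at most $C\eps r$. If $P$ is a supporting affine function of $u_\be$ at $x'\in\BB_{6r}$, it follows that
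\begin{equation}\label{eq:support}
0\le u_\be(x)-P(x)\le C\eps r\be\qquad\text{for }|x-x'|\le3\be .
\end{equation}

Use the coordinate $\zeta=(w-x')/\be$ on the fixed connected manifold $\{|\Re\zeta|<3\}\subset(\CC/2\pi i\ZZ)^n$. There $H=(\vp_\be-P)/\eps r\be$ is psh and at most $C$, and its maximum on the compact torus $\{\Re\zeta=0\}$ is zero. Such functions form a relatively compact family in $L^1_{\rm loc}$. Also $|\Omega|^2$ is comparable to Lebesgue measure in $\zeta$. By (P3) there is $c_0>0$ with $\int_{|\Re\zeta|\le1}e^{-c_0H}|\Omega|^2\le C$.

Together with \eqref{eq:support}, this bounds by $C$ the integral of $e^{m(u_\be-\vp_\be)/\be}|\Omega|^2$ over $\{|x-x'|\le\be\}$. Finally, $\BB_{5r}$ is covered by $C\be^{-n}$ such balls.
\end{proof}

Since $r$ is small, we can fix a multiple $m$ of $m_0$ with
\begin{equation}\label{eq:m}
\frac{c_0}{2\eps r}\le m\le\frac{c_0}{\eps r}.
\end{equation}
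Note that $m$ does not depend on $\be$.

\subsection{Extension of monomials}

Let $x_1\in\BB_r$. All the estimates below are uniform in $x_1$. By \eqref{eq:m} there is $k\in\ZZ^n$ with $|2k/m-\nabla Q(x_1)|\le C\eps r$. Put
$$
P_1(x)=Q(x_1)+\frac{2k}m\cdot(x-x_1)-C_1\eps r^2 .
$$
Let $2a>0$ be the least eigenvalue of $A$. By \eqref{eq:close}, for suitable $C_1$ and $C_2$,
\begin{align}
u_\be(x)-P_1(x)&\ge a|x-x_1|^2&&\text{on }\BB_{5r},\label{eq:peak1}\\
u_\be(x)-P_1(x)&\le C_2\eps r^2&&\text{for }|x-x_1|\le\be.\label{eq:peak2}
\end{align}
We assume $C_2\eps\le a$. Let $g_0$ be a constant multiple of the monomial $z^{-k}$ with
$$|g_0|^2=e^{mP_1(x)/\be},$$
regarded as a local section of $mL$.

To extend it we use an auxiliary metric. Let $s_j$ be the canonical section of $E_j$, with norm $|s_j|^2\le e^{-1}$. For suitable norms and small constants $\eps_j\ge0$, $\eps'>0$, the function
$$\eta=\sum_j\eps_j\log|s_j|^2-\eps'\sum_j\log(-\log|s_j|^2)\le0$$
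defines a complete K\"ahler metric $\om_P=\om_0+\ddb\eta$ of Poincar\'e type on $U$. On the tube over a fixed neighborhood of $x_0$ we have $|\be\eta|\le C$ and $\om_P\ge C^{-1}\sum i\,dw_j\wedge d\bar w_j$. For sections of $mL$ on $U$ set
$$
\|g\|^2=\int_U|g|_L^2\,e^{-(m-\be)\psi_\be-\be\eta}\,|\Omega|^2 .
$$
By Proposition \ref{prop:dom}(i), on $T_\be(\BB_{5r})$ the integrand is comparable to $|g|^2e^{-m\vp_\be/\be}|\Omega|^2$.

\begin{lemma}\label{lem:section}
For small $\be$ there is $g\in H^0(X,mL)$ with $\|g\|^2\le C\be^{-n}$ and $|g|\ge|g_0|/2$ at every point of the torus $T_\be(\{x_1\})$.
\end{lemma}

\begin{proof}
Let $\chi(x)\in[0,1]$ be equal to $1$ on $\BB_{3r}$, supported in $\BB_{4r}$, with $|\nabla\chi|\le C/r$. By \eqref{eq:peak1} and Lemma \ref{lem:int}, $\|\chi g_0\|^2\le C\be^{-n}$.

Regard sections of $mL$ on $U$ as $(n,0)$-forms with values in $mL-K_U$. The measure $|\Omega|^2$ defines a flat metric on $K_U$. So the smooth Hermitian metric underlying $\|\cdot\|$ has curvature
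$$(m-\be)(\om_0+\ddb\psi_\be)+\be\om_P\ge\be\om_P .$$
By the H\"ormander--Demailly theorem on the complete K\"ahler manifold $(U,\om_P)$ \cite[Th\'eor\`eme 4.1]{Dem}, there is $v$ with $\bar\partial v=g_0\bar\partial\chi$ and $\|v\|^2\le\be^{-1}\big\||\bar\partial\chi|_{\om_P}g_0\big\|^2$. On the support of $\bar\partial\chi$ we have $|x-x_1|\ge2r$. Thus \eqref{eq:peak1} and Lemma \ref{lem:int} give
\begin{equation}\label{eq:v}
\|v\|^2\le C'\be^{-n-1}e^{-4amr^2/\be}.
\end{equation}
The section $g=\chi g_0-v$ is holomorphic on $U$, and $\|g\|^2\le C\be^{-n}$ for small $\be$. We have $\psi_\be,\eta\le0$, and $|\Omega|^2$ dominates a smooth volume form on $X$. So $g$ is square integrable on $X$ and extends holomorphically across $D$.

The section $v$ is holomorphic on $T_\be(\BB_{3r})$. Apply the mean value inequality on the unit ball, in the coordinate $w/\be$, about any point of $T_\be(\{x_1\})$. On this ball \eqref{eq:peak2} gives
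$$\vp_\be\le u_\be\le P_1(x_1)+ar^2+C\be.$$
So at the center of the ball, by \eqref{eq:v},
$$
|v|^2\le C'e^{m(P_1(x_1)+ar^2)/\be}\|v\|^2\le C'\be^{-n-1}e^{-3amr^2/\be}\,|g_0|^2 .
$$
This is at most $|g_0|^2/4$ for small $\be$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:flat}]
With $g$ as in Lemma \ref{lem:section}, the function $\xi=m^{-1}\log|g|_L^2$ is $\om_0$-psh on $X$. On all of $U$ we have $\nu_\be\le C|\Omega|^2$ and $e^{\be\psi_\be-\be\eta}\ge C^{-1}$. Hence $\int e^{m(\xi-\psi_\be)}\nu_\be\le C\|g\|^2$, and
$$
\nu_\be\{\be(\xi-\psi_\be)>\eps r^2\}\le C\be^{-n}e^{-m\eps r^2/\be}\longrightarrow0\qquad\text{as }\be\to0 .
$$
By Proposition \ref{prop:dom}(ii), $\be\xi\le\be\psi_\be+2\eps r^2$ everywhere once $\be$ is small. On $T_\be(\{x_1\})$ this gives
$$
\vp_\be\ge\frac\be m\log|g|^2-2\eps r^2\ge P_1(x_1)-\frac\be m\log4-2\eps r^2\ge Q(x_1)-C\eps r^2 .
$$
Since $x_1\in\BB_r$ was arbitrary, \eqref{eq:goal} follows.
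\end{proof}

\section{Smooth convergence}\label{sec:smooth}

We keep the point $x_0$ satisfying \eqref{eq:alex}.

\begin{lemma}\label{lem:det}
We have $\det A=c\,e^{-tu(x_0)-\ell(x_0)}$.
\end{lemma}

\begin{proof}
Let $0<\kappa<a$. By Proposition \ref{prop:flat}, for small $r$ and then small $\be$, the function $\vp_\be-Q-\kappa|x-x_0|^2$ has an interior maximum on the compact tube $T_\be(\overline\BB_r)$. Likewise $\vp_\be-Q+\kappa|x-x_0|^2$ has an interior minimum. The left side of \eqref{eq:local} is at most $\det(A+2\kappa I)$ at the first point, and at least $\det(A-2\kappa I)$ at the second. The right side tends uniformly on the tube to $c\,e^{-tu(x_0)-\ell(x_0)}$, as $\be\to0$ and then $r\to0$. Finally let $\kappa\to0$.
\end{proof}

We use Savin's small perturbation theorem \cite[Theorem 1.1]{Savin} in the following form. Let $\mathcal F(D^2v,Dv,v,w)=0$ be a degenerate elliptic equation on the unit ball, of which $v=0$ is a solution. Suppose that, on a fixed neighborhood of the zero jet, $\mathcal F$ is uniformly elliptic and bounded in $C^2$. Then a solution of sufficiently small $L^\infty$ norm is as small as we wish in $C^{2,1/2}$ on the ball of radius $1/2$. The required smallness depends only on these bounds.

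\begin{prop}\label{prop:smooth}
There is $r>0$ such that $u$ is smooth on $\BB_{r/4}$, and $\vp_\be-u\to0$ uniformly on $T_\be(\BB_{r/4})$ with all derivatives in $w$.
\end{prop}

\begin{proof}
Lift $\vp_\be$ to a function of $w\in\CC^n$ that is periodic in $y$. For any $y_0\in\RR^n$ define, on the unit ball of $\CC^n$,
$$
\tilde\vp(w)=r^{-2}\big(\vp_\be(x_0+iy_0+rw)-u(x_0)-r\nabla Q(x_0)\cdot\Re w\big).
$$
By \eqref{eq:local} it solves an equation
\begin{equation}\label{eq:rescaled}
\det(4\tilde\vp_{j\bar k})=\tilde f\,e^{-tr^2\tilde\vp}.
\end{equation}
Let $q_0(w)=\frac12\langle A\Re w,\Re w\rangle$. Take $r$ small, and then $\be$ small. By Proposition \ref{prop:flat}, \eqref{eq:subseq} and Lemma \ref{lem:det}, both $\|\tilde\vp-q_0\|_{L^\infty}$ and $\|\tilde f-\det A\|_{C^3}$ are then as small as we wish, uniformly in $y_0$.

The function $q_0$ solves $\det(4(q_0)_{j\bar k})=\det A$, and the linearization there is elliptic with constant coefficients. By the implicit function theorem, \eqref{eq:rescaled} has a solution $q$ with the same boundary values as $q_0$ and with $\|q-q_0\|_{C^{4,1/2}}$ small.

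The difference $v=\tilde\vp-q$ is small in $L^\infty$ and solves
$$\det(4(q+v)_{j\bar k})-\tilde fe^{-tr^2(q+v)}=0.$$
If we extend the determinant by zero outside the semipositive Hermitian matrices, this equation satisfies Savin's hypotheses with uniform bounds. So for a fixed small $r$ and all small $\be$, the function $\tilde\vp$ is $C^{2,1/2}$-close to $q_0$ on the ball of radius $1/2$. Schauder estimates now bound every derivative of $\vp_\be$ on $T_\be(\BB_{r/3})$, uniformly in $\be$.

Since the period in $y$ is $2\pi\be$, the gradient bound gives $|\vp_\be-u_\be|\le C\be$ there. Thus $\vp_\be\to u$ uniformly, and the derivative bounds give smooth convergence over $\BB_{r/4}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:limit}]
Let $\mathcal R$ be the union of the balls given by Proposition \ref{prop:smooth}, over all $x_0$ satisfying \eqref{eq:alex}. It is open, and it has full measure by Alexandrov's theorem. This gives (ii). Passing to the limit in \eqref{eq:local} gives (i).
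\end{proof}

\section{Construction of the fibration}\label{sec:fib}

\subsection{Perturbing the tori}\label{subsec:tori}

The next step is a version of Zhang's perturbation argument \cite{Zhang}. We include the short proof available in our situation.

\begin{prop}\label{prop:tori}
Let $K\subset\mathcal R$ be compact. For small $\be$ in the subsequence, $T_\be(K)$ is contained in an open subset of the corner polydisc that is smoothly fibered by special Lagrangian tori.
\end{prop}

\begin{proof}
Choose open sets $K\subset W_1\Subset W_2\Subset W_3\Subset\mathcal R$. Write $y=\be\theta$ with $\theta\in\mathbb T=\RR^n/2\pi\ZZ^n$. Let $\bar u_\be(x)$ be the average of $\vp_\be$ over $y$. It is strictly convex on the orthant, and it converges smoothly to $u$ on $W_3$, where $D^2u>0$.

Over $W_3$ all derivatives of $\vp_\be$ in $(x,y)$ are bounded, and the period in $y$ is $2\pi\be$. Expanding in Fourier series, we get $\vp_\be-\bar u_\be=O(\be^\infty)$. Now
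$$\om_\be=\tfrac12\, d\sum_j(\partial_{x_j}\vp_\be\,dy_j-\partial_{y_j}\vp_\be\,dx_j).$$
So, in terms of the coordinate $p=\nabla\bar u_\be(x)$,
$$
2\be^{-1}\om_\be=d\big(p\cdot d\theta+O(\be^\infty)\big)\qquad\text{on }W_3\times\mathbb T .
$$
Moser's argument gives an embedding $\Psi$ of $W_2\times\mathbb T$, differing from the inclusion by $O(\be^\infty)$, with $\Psi^*(2\be^{-1}\om_\be)=\sum dp_j\wedge d\theta_j$.

By \eqref{eq:chart}, after multiplying $\Omega$ by a constant we have
$$
\Omega=\frac{h(z)}{h(0)}\bigwedge_j(d\theta_j-i\be^{-1}dx_j),\qquad \frac{h(z)}{h(0)}=1+O(\be^\infty).
$$
By the residue theorem, its integral over a torus $\{x=\mathrm{const}\}$ is exactly $(2\pi)^n$.

Let $\mathcal X$ be the inverse of $\nabla\bar u_\be$. For $x'\in W_1$ and a small function $f$ on $\mathbb T$ of mean zero, consider the graph
$$p=\nabla\bar u_\be(x')+\be\nabla f(\theta).$$
Its image under $\Psi$ is Lagrangian. The restriction of $\Psi^*\Im\Omega$ to the graph is $S(x',f)\,d\theta_1\wedge\dots\wedge d\theta_n$, where
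$$
S(x',f)=\Im\det\Big(I-i\,D\mathcal X\big(\nabla\bar u_\be(x')+\be\nabla f\big)\,D^2f\Big)+O(\be^\infty).
$$
The period of $\Omega$ is real, so $S(x',f)$ has mean zero. Thus $S(x',\cdot)$ maps a fixed ball in the mean zero subspace of $C^{2,1/2}(\mathbb T)$ to the mean zero subspace of $C^{0,1/2}(\mathbb T)$, with uniformly bounded derivatives. We have $S(x',0)=O(\be^\infty)$, and the linearization at $f=0$ is
$$
f\longmapsto-\operatorname{tr}\big(D^2\bar u_\be(x')^{-1}D^2f\big)+O(\be^\infty).
$$
This operator is invertible, with uniformly bounded inverse.

The implicit function theorem and elliptic regularity give smooth solutions $f_{x'}$ of $S(x',f_{x'})=0$. They depend smoothly on $x'$ and are $O(\be^\infty)$, together with their derivatives in $x'$. The map
$$
(x',\theta)\longmapsto\Psi\big(\mathcal X(\nabla\bar u_\be(x')+\be\nabla f_{x'}(\theta)),\,\theta\big)
$$
differs from the inclusion by $O(\be^\infty)$. After shrinking $W_1$ slightly, it is therefore an embedding whose image contains $T_\be(K)$. It sends each $\{x'\}\times\mathbb T$ to a special Lagrangian torus.
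\end{proof}

\subsection{Proof of Theorem \ref{thm:SYZ}}

Suppose that the conclusion fails for some $\delta$ along a sequence $\be\to0$. Pass to a subsequence as in Theorem \ref{thm:limit}. By Lemma \ref{lem:mass} and the bound $\nu_\be\le C\mu_\be$, there are compact sets $K\subset\mathcal R$, one at each corner, whose tubes have total $\nu_\be$-measure at least $1-\delta$ for small $\be$. By Proposition \ref{prop:tori} these tubes lie in disjoint open sets fibered by special Lagrangian tori. Since $\nu_\be$ is the normalized volume form of $\om_\be$, this is a contradiction.\qed

\subsection{K\"ahler--Einstein Fano manifolds and cubic threefolds}

\begin{proof}[Proof of Corollary \ref{cor:Fano}]
The existence statement is the familiar interpolation in the angle, and it follows from the estimates above. Take $B=D$. Then $F_1$ is the Ding functional of $X$ itself. By (K2), $F_1(\psi)\ge\sigma e(\psi)-A$ for all bounded normalized $\psi$. Lemma \ref{lem:MT} with $b=1$ gives $F_\be(\psi)\ge(\sigma/2)e(\psi)-C/\be$. By (K2) again, $(X,(1-\be)D)$ admits a K\"ahler--Einstein metric.

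Now let $X\subset\mathbb P^4$ be a smooth cubic threefold. It has finite automorphism group, and it is K\"ahler--Einstein by Liu--Xu \cite{LX}. At a general point its second fundamental form is nondegenerate. So a general tangent plane $\Pi$ at that point meets $X$ in a cubic curve with an ordinary node, and all singularities of such a curve are nodes.

Let $H_1,H_2$ be general hyperplane sections of $X$ containing $\Pi\cap X$. They are smooth, and they meet transversally away from the nodes. Put $D=H_1+H_2\in|-K_X|$. Near a node there are coordinates in which
$$H_1=\{z_3=0\},\qquad H_2=\{z_3=z_1z_2\}.$$
Thus $(X,D)$ is log canonical by inversion of adjunction. Every monomial valuation with positive weights satisfying $v_3>v_1+v_2$ has log discrepancy
$$(v_1+v_2+v_3)-v_3-(v_1+v_2)=0.$$
On a log resolution, a valuation of log discrepancy zero is monomial along the divisors with $a_j=0$. If the weights are rationally independent, three such divisors are needed, so its center is a corner. Hence $(X,D)$ has maximal boundary.
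\end{proof}

\end{document}
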